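\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\adj}{adj}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\title{Manin's Conjecture for Pencils of Quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D45; 11P55, 14G05, 14G10}

\begin{document}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant and a power saving, for the blow-up of projective space along any smooth intersection of two quadrics of dimension at least two. The first case is the blow-up of $\PP^4$ along a quartic del Pezzo surface. We also continue the height zeta function past its pole and give a geometric formula for its whole polar part.
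\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\geq5$ and let $Q=(Q_1,Q_2)$ be a pair of quadratic forms in $n$ variables with integral matrices. We study the rational points on the hypersurface $Y\subset\PP^1\times\PP^{n-1}$ with equation
\[
t_1Q_1(x)+t_2Q_2(x)=0,
\]
assuming only that $Y$ is smooth. Equivalently, the base locus $V:Q_1=Q_2=0$ is smooth of codimension two in $\PP^{n-1}$. Then $Y$ is a Fano variety of Picard rank two. Its first projection is a fibration into quadrics $Y_t$, and its second is the blow-up of $V$.

Write $|\cdot|$ for the Euclidean norm. An anticanonical height on $Y$ is
\[
H(t,x)=|t|\,|x|^{n-2},
\]
where $t$ and $x$ are primitive integer vectors. The exceptional divisor may contain $\gg B^2$ points of height at most $B$, and for $n=5$ a singular fibre may contain $\gg B\log B$. So we let $U$ be the complement of the exceptional divisor and the singular fibres, and put
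\[
N_{U,H}(B)=\#\{y\in U(\QQ):H(y)\leq B\}.
\]
The conjectures of Manin \cite{FMT89} and Peyre \cite{Pey95} predict the first term in the following formula.

\begin{thm}\label{thm:asym}
There are constants $\delta>0$ and $\gamma\in\RR$ such that
\[
N_{U,H}(B)=c_{Y,H}B\log B+(\gamma-c_{Y,H})B+O(B^{1-\delta}).
\]
Here $c_{Y,H}=\frac{2}{n(n-2)}\tau>0$ is Peyre's constant, where $\tau=\tau_\infty\prod_p\tau_p$ and
\[
\tau_\infty=\frac12\int_{S^{n-1}}\frac{\dd x}{|Q(x)|},\qquad
\tau_p=\Big(1-\frac1p\Big)\int_{\ZZ_p^n\setminus p\ZZ_p^n}\frac{\dd x}{|Q(x)|_p}.
\]
\end{thm}

The conjectures say nothing about lower order coefficients such as $\gamma$, and Browning \cite[\S2]{Bro07} has asked for a geometric understanding of them. The same question is raised by Loughran \cite{Lou10}, whose formula for the height zeta function of a singular sextic del Pezzo surface contains an unexplained constant $\lambda$. Our second theorem answers it for $Y$, by attaching one function to each of the two contractions.

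If $Y_t$ is a smooth fibre over $t\in\PP^1(\QQ)$, then the number of $x\in Y_t(\QQ)$ with $|x|^{n-2}\leq B$ is $(c(t)+o(1))B$, where $c(t)\geq0$ is Peyre's constant for this quadric (see \cite{HB96,Pey95}). To the fibration we attach
\[
\Phi_1(s)=\sum_{Y_t\text{ smooth}}\frac{c(t)}{|t|^s},\qquad \re(s)>1.
\]
Next let $\omega$ be Peyre's Tamagawa measure on the adelic space $\PP^{n-1}(\mathbb{A})$ for the height $|x|^n$. Let $D(x)=\prod_v|x_v|_v^2/|Q(x_v)|_v$ be the height attached to the exceptional divisor, which is finite almost everywhere. To the blow-up we attach
\[
\Phi_2(s)=\frac1n\int_{\PP^{n-1}(\mathbb{A})}D(x)^s\dd\omega,\qquad \re(s)<1.
\]
Finally let $Z_{U,H}(s)=\sum_{y\in U(\QQ)}H(y)^{-s}$ be the height zeta function.

\begin{thm}\label{thm:HZF}
There is $\delta>0$ such that $\Phi_1$ continues meromorphically to $\re(s)>1-\delta$, and $\Phi_2$ to $\re(s)<3/2$. Each has a single pole there, which is simple and at $s=1$. The residues are $\tau/(n-2)$ and $-\tau/n$ respectively. For $1-\delta<\re(s)<3/2$ we have
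\[
Z_{U,H}(s)=\frac{\Phi_1(s)+\Phi_2(s)}{s-1}+G(s),
\]
where $G$ is holomorphic and of polynomial growth. In particular, $\gamma$ is the sum of the constant terms of the Laurent expansions of $\Phi_1$ and $\Phi_2$ at $s=1$.
\end{thm}

Thus $\gamma$ consists of a term of local nature and a regularised sum of the Peyre constants of the fibres. Convergent sums of the latter kind are the leading constants predicted by Batyrev and Tschinkel \cite{BT98} for other polarisations. The constant $\lambda$ of \cite{Lou10} has a similar origin. It is produced there by subtracting an integral from a sum over the fractions $\alpha_1/(\eta_1\eta_3\eta_4)=x_6/x_5$, and these fractions index the fibres of a conic bundle.

The closest earlier results concern pencils in fewer variables. For $n=3$ the variety $Y$ is a quintic del Pezzo surface, and Heath-Brown and Loughran \cite{HBL} proved Manin's conjecture for it in the Galois general case. For $n=4$, Bonolis, Browning and Huang \cite{BBH} proved it outside a thin set for a family of diagonal pencils with $V(\RR)=\emptyset$. Neither paper obtains a power saving or a second term. The general theorems of Schindler \cite{Sch} and Hochfilzer \cite{Hoc} on bihomogeneous forms need both factors to have large dimension. We know of no earlier treatment of any case with $n\geq5$. We make no progress on counting the points of $V$ itself, for which the circle method is known to succeed when $n\geq10$ \cite{LRV}.

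Like \cite{BBH} and \cite{HBL}, we follow Browning and Heath-Brown \cite{BHB} in using the fibration when $|t|$ is small and the other projection when $|t|$ is large. In those papers the two ranges at best touch, and an upper bound has to bridge them. Here we make them overlap. On the fibres, the circle method and the Weyl bound for Dirichlet $L$-functions reach $|t|\leq|x|^{18/31-\ve}$. On the blow-up, we replace the geometry of numbers by Poisson summation and reach $|t|\geq|x|^{4/7+\ve}$. For $n=5$ the margin is narrow, and the Burgess bound would not be enough. The overlap has a second use. Comparing the two estimates in it yields the continuation of $\Phi_1$, so we never have to average the singular series of the fibres directly.

\textbf{Notation}: Implied constants may depend on $Q$, on an arbitrarily small $\ve>0$ and on an arbitrarily large $A>0$. The values of $\ve$ and $A$ may change from line to line. As we use Roth's theorem, the constants are not effective. We write $e(z)=e^{2\pi iz}$ and $e_q(z)=e(z/q)$, and $|\cdot|_p$ is the maximum norm. Polynomial growth always refers to vertical strips, away from the poles.

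\section{Preliminary Steps}

\subsection{Some Geometry}

For a pair $\beta=(\beta_1,\beta_2)$ let $F_\beta=\beta_1Q_1+\beta_2Q_2$, with matrix $M_\beta$. Put
\[
\Delta(\beta)=\det M_\beta,\qquad F_\beta^*(u)=u^T\adj(M_\beta)u,
\]
and, for real $\beta\neq0$, put $\kappa(\beta)=|\Delta(\beta)|/|\beta|^n\ll1$.

\begin{lem}\label{lem:geom}
The following hold.
\begin{enumerate}
\item[(a)] The form $\Delta$ is separable, and $M_\beta$ has rank at least $n-1$ for all $\beta\neq0$.
\item[(b)] The group $\Pic(Y)$ is free on the pull-backs $H_1,H_2$ of the two hyperplane classes. The exceptional divisor has class $E=2H_2-H_1$, we have $-K_Y=H_1+(n-2)H_2=nH_2-E$, and $H_1$ and $E$ span the effective cone.
\item[(c)] The dual variety of $V$ is an integral hypersurface $\Gamma(u)=0$ of degree at least $2$, with $\Gamma\in\ZZ[u]$.
\item[(d)] There is an even integer $b\neq0$ with the following property. If $p\nmid b$ and $p\nmid u$, then $V$ is smooth modulo $p$, and its section by $u\cdot x=0$ is a complete intersection of dimension $n-4$ with finitely many singular points. It has none if $p\nmid\Gamma(u)$.
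\end{enumerate}
\end{lem}

\begin{proof}
By \cite[Prop. 2.1]{Rei72}, over an algebraic closure we may write $F_\beta=\sum_iL_i(\beta)x_i^2$ with pairwise non-proportional linear forms $L_i$. The same is true modulo all large primes. This gives (a). Part (b) is standard for a blow-up; the last claim holds because $H_1$ and $E$ are effective and not big.

A singular point $x$ of a hyperplane section satisfies $u=M_\beta x$ for some $\beta\neq0$. If $\Delta(\beta)\neq0$, then $\beta$ determines $x$ and is a zero of the non-zero binary form $F_\beta^*(u)=\sum_iu_i^2\prod_{j\neq i}L_j(\beta)$. If $L_i(\beta)=0$, then $x$ lies on a fixed line through the $i$th coordinate point, which is not on $V$. So there are finitely many such $x$. Hence the dual variety is a hypersurface, and it is not linear by biduality. Spreading out gives the rest of (d).
\end{proof}

\subsection{Some Estimates}

We begin with four results from the literature.

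\begin{lem}\label{lem:quoted}
Let $R\geq1$.
\begin{enumerate}
\item[(a)] \textup{(Salberger \cite{Sal23})} The affine cone over a fixed integral projective variety over $\QQ$, of dimension $r\geq1$ and degree at least $2$, has $O(R^{r+\ve})$ integer points of norm at most $R$.
\item[(b)] \textup{(Heath-Brown \cite[Thm. 2]{HB02})} An integral quadratic form in $n$ variables of rank at least $3$ has $O(R^{n-2+\ve})$ integer zeros of norm at most $R$, uniformly in the form.
\item[(c)] \textup{(Deligne, Hooley \cite{Hoo91})} A projective complete intersection over $\FF_p$ of given multidegree and dimension $r$, whose singular locus has dimension $r'\geq-1$, has $\#\PP^r(\FF_p)+O(p^{(r+r'+1)/2})$ points.
\item[(d)] \textup{(Petrow and Young \cite{PY23}, extending \cite{CI00})} A primitive Dirichlet character $\chi$ of conductor $q$ satisfies $L(1/2+iv,\chi)\ll(q(1+|v|))^{1/6+\ve}$.
\end{enumerate}
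\end{lem}

The next lemma shows that few fibres are close to being singular.

\begin{lem}\label{lem:t}
Let $T,\ell\geq1$ with $\ell\in\ZZ$, and let $\eta>0$. The number of primitive $t\in\ZZ^2$ with $|t|\ll T$, $\ell\mid\Delta(t)$ and $\kappa(t)\leq\eta$ is $O(\ell^\ve(1+\eta T^2/\ell))$. If $\Delta(t)\neq0$ then $\kappa(t)\gg|t|^{-2-\ve}$. Moreover
\begin{equation}\label{averages}
\sum_{\substack{t\text{ primitive},\ |t|\ll T\\ \Delta(t)\neq0}}\kappa(t)^{-1/2}\ll T^2,\qquad
\sum_{\substack{a\bmod q\\ (a_1,a_2,q)=1}}(q,\Delta(a))^{1/2}\ll q^{2+\ve}.
\end{equation}
\end{lem}

\begin{proof}
As $\Delta$ is separable, it has $O(\ell^\ve)$ zeros in $\PP^1(\ZZ/\ell\ZZ)$. This gives the second bound in \eqref{averages}, and places $t$ in one of $O(\ell^\ve)$ lattices of index $\ell$. Near a real zero of $\Delta$, the function $\kappa$ is comparable to the angular distance from that zero. So $t$ lies in one of $O(1)$ symmetric convex sets of area $O(\eta T^2)$. Such a set contains $O(1+\eta T^2/\ell)$ primitive vectors of each lattice. The lower bound for $\kappa(t)$ is Roth's theorem, and is trivial near a rational zero. Summing over dyadic $\eta$ with $\ell=1$ gives the first bound in \eqref{averages}.
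\end{proof}

\begin{lem}\label{lem:gauss}
If $a\in\ZZ^2$, $(a_1,a_2,q)=1$ and $u\in\ZZ^n$, then
\[
G_q(a,u):=\sum_{x\bmod q}e_q(F_a(x)+u\cdot x)\ll q^{n/2}(q,\Delta(a),F_a^*(u))^{1/2}.
\]
\end{lem}

\begin{proof}
We may take $a$ primitive. The minors of $M_\beta$ of order $n-1$ have no common zero, so by the Nullstellensatz their greatest common divisor at $a$ is bounded. Hence all but one of the elementary divisors of $M_a$ are bounded, and
\[
|G_q(a,u)|^2\leq q^n\#\{x\bmod q:2M_ax\equiv0\}\ll q^n(q,\Delta(a)).
\]
Translating $x$ by the kernel of $M_a$ modulo $q$, we see that the sum vanishes unless $u\equiv M_ay$ for some $y$. In that case $F_a^*(u)\equiv\Delta(a)F_a(y)\pmod q$, so $(q,\Delta(a))$ divides $F_a^*(u)$.
\end{proof}

For a smooth function $w$ supported in $[1/4,4]$, put
\[
J(\beta,\xi)=\int_{\RR^n}w(|x|)e(F_\beta(x)-\xi\cdot x)\dd x.
\]

\begin{lem}\label{lem:J}
We have
\[
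J(\beta,\xi)\ll\min\big\{(1+|\beta|)^{-2},\ \kappa(\beta)^{-1/2}(1+|\beta|)^{-n/2}\big\}.
\]
There is $c_0>0$ such that $J(\beta,\xi)\ll(1+|\xi|)^{-A}$ whenever $|\beta|\leq c_0|\xi|$.
\end{lem}

\begin{proof}
Expanding $|J|^2$ and integrating by parts gives
\[
|J|^2\ll\int_{|h|\leq8}(1+|M_\beta h|)^{-A}\dd h\ll\prod_j(1+|\nu_j|)^{-1},
\]
where the $\nu_j$ are the eigenvalues of $M_\beta$. By Lemma \ref{lem:geom}(a), $n-1\geq4$ of them have size $\asymp|\beta|$, and the last has size $\asymp\kappa(\beta)|\beta|$. The final claim follows by repeated integration by parts.
\end{proof}

\subsection{Calculating Peyre's Constant}

The variety $Y$ is rational, and the Galois action on its Picard group is trivial. So Peyre's constant is $\alpha(Y)$ times the Tamagawa volume. By Lemma \ref{lem:geom}(b),
\[
\alpha(Y)=\int_{0\leq h_1\leq2h_2}e^{-h_1-(n-2)h_2}\dd h_1\dd h_2=\frac{2}{n(n-2)}.
\]
The real component of $\omega$ comes from half the surface measure on $S^{n-1}$. Its $p$-adic component, including the convergence factor $1-1/p$, comes from Haar measure on $\ZZ_p^n\setminus p\ZZ_p^n$. Thus
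\[
\Phi_2(s)=\frac1{2n}\int_{S^{n-1}}|Q(x)|^{-s}\dd x\,\prod_pI_p(s),\qquad
I_p(s)=\int_{\ZZ_p^n\setminus p\ZZ_p^n}|Q(x)|_p^{-s}\dd x.
\]
Since $-K_Y=nH_2-E$, the local Tamagawa measure of $Y$ is that of $\PP^{n-1}$ multiplied by $|x|_v^2/|Q(x)|_v$. The convergence factors for $Y$ are $(1-1/p)^2$. Hence the Tamagawa volume of $Y$ is $\tau$, and $c_{Y,H}$ is the predicted constant.

\begin{lem}\label{lem:Phi2}
The function $\Phi_2(s)/\zeta(2-s)$ extends holomorphically to $\re(s)\leq3/2$ and is bounded there in vertical strips. Its value at $s=1$ is $\tau/n>0$.
\end{lem}

\begin{proof}
As $V$ is smooth, at each place the vectors of norm one with $|Q(x)|_v\leq\eta$ have measure $O(\eta^2)$. So each local factor is holomorphic for $\re(s)<2$, and positive at $s=1$. For $p\nmid b$ and $k\geq1$, Hensel's lemma shows that the primitive $x$ with $p^k\mid Q(x)$ have measure $b_pp^{-2k}$, where
\[
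b_p=(p-1)p^{2-n}\#V(\FF_p)=1+O(1/p)
\]
by Lemma \ref{lem:quoted}(c). Therefore
\[
I_p(s)=1-p^{-n}+b_p\frac{p^{s-2}-p^{-2}}{1-p^{s-2}},
\]
and $(1-p^{s-2})I_p(s)=1+O(p^{\re(s)-3}+p^{-2})$. The lemma follows.
\end{proof}

\section{The Proof}

\subsection{Passage to Smooth Sums}

For $x\in\ZZ^n$ with $Q(x)\neq0$, let $d(x)$ be the greatest common divisor of $Q_1(x)$ and $Q_2(x)$, and let $t(x)=(Q_2(x),-Q_1(x))/d(x)$. For a function $f$ on $(0,\infty)^2$ put
\[
\cM(f)=\sum_{\substack{x\in\ZZ^n,\ Q(x)\neq0\\ \Delta(t(x))\neq0}}f(|x|,|t(x)|).
\]
We do not require $x$ to be primitive. So with $f_s(y,z)=(y^{n-2}z)^{-s}$ we have
\begin{equation}\label{zeta}
\cM(f_s)=2\zeta((n-2)s)Z_{U,H}(s).
\end{equation}

Each contraction suggests an approximation to $\cM$. From now on, sums over $t$ run over primitive vectors, up to sign, with $\Delta(t)\neq0$. Let $\sigma(d)$ be the Haar measure of the set of $x\in\widehat{\ZZ}^n$ such that $Q_1(x)$ and $Q_2(x)$ generate the ideal $d\widehat{\ZZ}$. Define
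\begin{align*}
\cM_1(f)&=2\zeta(n-2)\sum_tc(t)\int_0^\infty f(y,|t|)\dd(y^{n-2}),\\
\cM_2(f)&=\sum_{d=1}^\infty\sigma(d)\int_{\RR^n}f\Big(|x|,\frac{|Q(x)|}{d}\Big)\dd x.
\end{align*}
We say that $f$ has \emph{scale} $(X,T)$ if $f(y,z)=W(y/X,z/T)$ with $W$ smooth and supported in $[1/2,2]^2$. Put $\theta=29/50$, so that $4/7<\theta<18/31$.

\begin{prop}\label{prop:main}
Let $f$ have scale $(X,T)$ with $X,T\gg1$.
\begin{enumerate}
\item[(a)] If $T\ll X^\theta$, then $\cM(f)=\cM_1(f)+O(X^{n-2-1/700}T)$.
\item[(b)] If $T\gg X^\theta$, then $\cM(f)=\cM_2(f)+O(X^{n-2-1/700}T)$.
\end{enumerate}
The implied constants are $O(\|W\|_{C^k})$ for some fixed $k$.
\end{prop}

In proving this we may assume that $X$ is large. By expanding $W$ in a Fourier series, we may also assume that
\[
f(y,z)=w(y/X)g(z/T),
\]
with $w$ and $g$ smooth and supported in $[1/4,4]$. Every estimate below is linear in each of $w$ and $g$ and uses boundedly many of their derivatives. This accounts for the last assertion, and we suppress the dependence.

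\subsection{The Circle Method on a Fibre}

We start on part (a). Put
\[
R_t=\sum_{F_t(x)=0}w(|x|/X).
\]
By Lemma \ref{lem:quoted}(a), the vectors with $Q(x)=0$ contribute $O(X^{n-3+\ve})$ to $R_t$. Hence
\begin{equation}\label{fibres}
\cM(f)=\sum_tg(|t|/T)R_t+O(X^{n-3+\ve}T^2).
\end{equation}

Fix $t$ with $|t|\asymp T$, and put $\beta=t/|t|$ and $P=X|t|^{1/2}$. By \cite[Thm. 1]{HB96}, the indicator function of $0\in\ZZ$ is
\[
m\mapsto\frac{c_P}{P^2}\sum_{q=1}^\infty\ \sum_{\substack{a\bmod q\\ (a,q)=1}}e_q(am)\,h\Big(\frac qP,\frac m{P^2}\Big),
\]
where $c_P=1+O(P^{-A})$ and $h(r,y)=0$ for $r>\max(1,2|y|)$. By \cite[Lemmas 5 and 9]{HB96}, for $r\ll1$ and fixed $\psi\in C_c^\infty(\RR)$ we have
\begin{gather*}
\partial_r^i\partial_y^jh(r,y)\ll_{i,j}r^{-1-i-j}\big(r^A+\min\{1,(r/|y|)^A\}\big),\\
\int\psi(y)h(r,y)\dd y=\psi(0)+O(r^A).
\end{gather*}
Choose $\psi$, independently of $t$, equal to $1$ on the values of $F_\beta(x)$ with $|x|\leq4$. Let $p(r,v)=\int\psi(y)h(r,y)e(-vy)\dd y$. This vanishes unless $r\ll1$. Integration by parts, and the inequality $|e(-vy)-1|\ll|vy|$, give respectively
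\begin{equation}\label{p}
(r\partial_r)^i(v\partial_v)^jp(r,v)\ll_{i,j}(1+r|v|)^{-A},\qquad p(r,v)=1+O(r(1+|v|)).
\end{equation}
Poisson summation now yields
\begin{equation}\label{delta}
R_t=c_P\frac{X^{n-2}}{|t|}\sum_{u\in\ZZ^n}\sum_{q=1}^\infty q^{-n}S_q(u)I(q/P,u),
\end{equation}
where
\[
S_q(u)=\sum_{\substack{a\bmod q\\ (a,q)=1}}G_q(at,u),\qquad
I(r,u)=\int_\RR p(r,v)J\Big(v\beta,\frac{u}{r|t|^{1/2}}\Big)\dd v.
\]
The sum $S_q(u)$ is multiplicative in $q$. By Lemma \ref{lem:gauss},
\begin{equation}\label{Sq}
S_q(u)\ll q^{n/2+1}(q,\ell)^{1/2},\qquad \ell=\ell(t,u):=(\Delta(t),F_t^*(u)).
\end{equation}

Consider first $u=0$. Let $\mathfrak{J}=\int J(v\beta,0)\dd v$ and $\mathfrak{S}=\sum_qq^{-n}S_q(0)$. Lemma \ref{lem:J} and \eqref{p} give $\mathfrak{J}\ll1$ and $I(r,0)=\mathfrak{J}+O(r^{1/3})$ for all $r>0$. Since $\sum_qq^{-7/6}(q,\Delta(t))^{1/2}\ll X^\ve$, we have $\mathfrak{S}\ll X^\ve$, and the term $u=0$ in \eqref{delta} is
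\begin{equation}\label{zero}
\frac{X^{n-2}}{|t|}\big(\mathfrak{S}\mathfrak{J}+O(X^{-1/3+\ve})\big).
\end{equation}

For $u\neq0$ it is important that $I(q/P,u)$ does not oscillate with $q$.

\begin{lem}\label{lem:I}
For $u\neq0$, $r\ll1$ and $i\geq0$ we have
\[
(r\partial_r)^iI(r,u)\ll_i\kappa(t)^{-1/2}\Big(\frac{r\sqrt T}{|u|}\Big)^{n/2-1}\Big(1+\frac{|u|}{\sqrt T}\Big)^{-A}.
\]
\end{lem}

\begin{proof}
Let $i=0$ and $\xi=u/(r|t|^{1/2})$, and apply Lemma \ref{lem:J} and \eqref{p}. The range $|v|\leq c_0|\xi|$ contributes $O(|\xi|(1+|\xi|)^{-A})$. The other range contributes $O(\kappa(t)^{-1/2}|\xi|^{1-n/2}(1+r|\xi|)^{-A})$. Both are acceptable. For $i>0$, rescale $v$ and $x$ to write
\[
I(r,u)=r^{n-2}\iint p(r,v/r^2)\,w(r|x|)\,e\big(vF_\beta(x)-|t|^{-1/2}u\cdot x\big)\dd x\dd v.
\]
The phase does not involve $r$. So $r\partial_r$ produces integrals of the same kind, in which $p$ may be replaced by $r\partial_rp$ or $v\partial_vp$, and $w(y)$ by $yw'(y)$. The same bound applies to these.
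\end{proof}

\subsection{Sum over $q$}

Put $U_0=X^\ve\sqrt T$. By Lemma \ref{lem:I}, the terms of \eqref{delta} with $|u|>U_0$ are negligible.

\begin{lem}\label{lem:q}
Let $0<|u|\leq U_0$ and $1\ll R\ll P$. Let $\phi$ be supported in $[1/2,2]$ with $\phi^{(i)}\ll_i1$. Then
\[
\sum_qS_q(u)\phi(q/R)\ll X^\ve R^{n/2+1}\cB(t,u),
\]
where we may take
\begin{enumerate}
\item[(a)] $\cB=P$ in all cases;
\item[(b)] $\cB=P^{1/2}$, if $F_t^*(u)\neq0$ or $n=5$;
\item[(c)] $\cB=T^{5/6}\ell^{1/2}$, if $n=5$ and $F_t^*(u)$ is not a square.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from \eqref{Sq}. Write $\Delta=\Delta(t)$ and $F^*=F_t^*(u)$. For $q=p^k$ with $p\nmid2\Delta$, completing the square gives
\[
S_q(u)=\Big(\frac\Delta q\Big)\Big(\sum_{y\bmod q}e_q(y^2)\Big)^n\sum_{\substack{a\bmod q\\ p\nmid a}}\Big(\frac aq\Big)^ne_q(-\overline{4a\Delta}F^*).
\]
If $p\nmid F^*$, this vanishes for $k\geq2$ and has modulus at most $p^{(n+1)/2}$ for $k=1$. If $n=5$, then $S_p(u)=(\frac{F^*}{p})p^3$, whether or not $p\mid F^*$.

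Suppose that $F^*\neq0$. Write $q=q_1q_2$, where $q_1$ is composed of primes dividing $2\Delta F^*$ and $q_2$ is coprime to them. There are $O(X^\ve)$ choices of $q_1\leq2R$. Each contributes
\[
\ll q_1^{(n+3)/2}(R/q_1)^{(n+3)/2}=R^{(n+3)/2},
\]
which gives (b). If $F^*=0$ and $n=5$, we define $q_1$ using $2\Delta$ instead. Then only square-full $q_2$ contribute, and \eqref{Sq} leads to the same bound.

In case (c), the generating series of $q_2^{-3}S_{q_2}(u)$ is $L(s,\chi)/L(2s,\chi^2)$, where $\chi$ is the character $(\frac{F^*}{\cdot})$ restricted to integers coprime to $2\Delta F^*$. It is non-principal, and its conductor is $\ll|F^*|\ll X^\ve T^5$. By Lemma \ref{lem:quoted}(d) and the Phragm\'en--Lindel\"of principle, the series is $O(X^\ve T^{5/6}|s|)$ for $\re(s)\geq1/2+\ve$. Mellin inversion and \eqref{Sq} now show that each $q_1$ contributes
\[
\ll X^\ve q_1^{7/2}\ell^{1/2}(R/q_1)^{7/2}T^{5/6},
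\]
as required.
\end{proof}

Insert a smooth dyadic partition of the range of $q$ into \eqref{delta}, and note that $r\sqrt T\asymp q/X$. Lemmas \ref{lem:I} and \ref{lem:q} show that the terms $u\neq0$ contribute $O(X^\ve E_t)$, where
\[
E_t=\frac{X^{n/2-1}}{T}\,\kappa(t)^{-1/2}\sum_{0<|u|\leq U_0}|u|^{1-n/2}\cB(t,u)
\]
and $\cB$ denotes the least of the available values. For fixed $t$ this contribution is $o(X^{n-2})$ as $X\to\infty$. Comparing \eqref{zero} with the asymptotic formula that defines $c(t)$, we deduce that
\[
\frac{X^{n-2}}{|t|}\mathfrak{S}\mathfrak{J}=2\zeta(n-2)c(t)\int_0^\infty w(y/X)\dd(y^{n-2}).
\]
So the main terms in \eqref{fibres} add up to $\cM_1(f)$, and
\begin{equation}\label{M1bound}
\cM_1(f)\ll X^{n-2+\ve}T.
\end{equation}

\subsection{Sum over $t$}

The errors in \eqref{fibres} and \eqref{zero} are acceptable, so the next lemma completes the proof of Proposition \ref{prop:main}(a).

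\begin{lem}
If $T\ll X^\theta$, then $\sum_{|t|\asymp T}E_t\ll X^{n-2-1/600+\ve}T$.
\end{lem}

\begin{proof}
We omit factors $X^\ve$, and recall that $P\asymp X\sqrt T$. The sum of $|u|^{1-n/2}$ over $0<|u|\leq U_0$ is $O(T^{n/4+1/2})$.

Let $n\geq6$. By Lemma \ref{lem:quoted}(b), the same sum over the zeros of $F_t^*$ is $O(T^{n/4-1/2})$. Using Lemma \ref{lem:q}(a),(b) and \eqref{averages}, we get
\[
\frac{1}{X^{n-2}T}\sum_tE_t\ll\frac{T^{(n+3)/4}}{X^{(n-3)/2}}+\frac{T^{n/4}}{X^{n/2-2}}.
\]
This is largest for $n=6$, where it is $O(X^{-1/8})$.

Now let $n=5$. Let $\mathcal{R}(u)$ be the resultant of $\Delta(t)$ and $F_t^*(u)$ as binary forms in $t$. It is a non-zero polynomial in $u$, because $\adj(M_t)\neq0$ at each root of $\Delta$. As $t$ is primitive, $\ell(t,u)$ divides $\mathcal{R}(u)$. Call $(t,u)$ \emph{exceptional} if $\mathcal{R}(u)=0$ or if $F_t^*(u)$ is a square, possibly zero.

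We claim that for each $t$ and $1\leq R\leq U_0$ there are $O(R^4)$ exceptional $u$ with $|u|\leq R$. This is clear for the zeros of $\mathcal{R}$. After a bounded unimodular substitution, the coefficient $a$ of $u_1^2$ in $F_t^*$ is non-zero. Then
\[
aF_t^*(u)=L(u)^2+F'(u_2,\ldots,u_5),
\]
where $L=au_1+\cdots$ is linear and $F'$ is a non-zero form. The zeros of $F'$ give $O(R^4)$ vectors $u$. For any other $(u_2,\ldots,u_5)$, the equation $L^2-az^2=-F'$ has $O(X^\ve)$ solutions $(L,z)$ of size $X^{O(1)}$. This proves the claim.

So the sum of $|u|^{-3/2}$ over exceptional $u$ is $O(T^{5/4})$. By Lemma \ref{lem:q}(b) and \eqref{averages}, the exceptional pairs contribute
\[
\ll X^{3/2}T^{-1}\cdot T^{5/4}\cdot P^{1/2}\cdot T^2\ll X^2T^{5/2}.
\]
For the other pairs we fix $u$ first. There are $O(X^\ve)$ choices for $\ell\mid\mathcal{R}(u)$, and for a dyadic value $T^{-2-\ve}\ll\eta\ll1$ of $\kappa(t)$. By Lemma \ref{lem:t} and Lemma \ref{lem:q}(b),(c), each choice contributes
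\[
\ll\Big(1+\frac{\eta T^2}{\ell}\Big)\eta^{-1/2}\min\{P^{1/2},T^{5/6}\ell^{1/2}\}\ll TP^{1/2}+T^{17/6}
\]
to $\sum_t\kappa(t)^{-1/2}\cB(t,u)$. Summing over $u$, these pairs contribute
\[
\ll X^{3/2}T^{3/4}(TP^{1/2}+T^{17/6})\ll X^2T^2+X^{3/2}T^{43/12}.
\]
Altogether
\[
\frac1{X^3T}\sum_tE_t\ll\frac{T^{3/2}}X+\frac{T^{31/12}}{X^{3/2}},
\]
and $31\theta/12-3/2=-1/600$.
\end{proof}

\subsection{Sum over $x$ via Congruences}

We turn to part (b), where we sort the vectors $x$ by the divisors of $d(x)$. The relevant exponential sum is
\[
\cS_m(u)=\sum_{\substack{x\bmod m\\ m\mid Q(x)}}e_m(u\cdot x),
\]
which is multiplicative in $m$. Sums of this type were studied by Browning and Munshi \cite{BM13}, and we use the dual variety as they do. For $u\neq0$ let $\gcd(u)$ be the greatest common divisor of its coordinates.

\begin{lem}\label{lem:Sm}
We have $\rho(m):=m^{-n}\cS_m(0)\ll m^{-2+\ve}$. For $u\neq0$,
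\[
\sum_{m\leq R}|\cS_m(u)|\ll(R|u|)^\ve\gcd(u)^{(n-3)/2}\times
\begin{cases}R^{n/2},&\Gamma(u)\neq0,\\ R^{(n+1)/2},&\Gamma(u)=0.\end{cases}
\]
\end{lem}

\begin{proof}
Detect the congruences with additive characters. Lemma \ref{lem:gauss} and \eqref{averages} give
\begin{equation}\label{crude}
\begin{split}
\cS_m(u)&=m^{-2}\sum_{k\mid(m,u)}k^n\sum_{\substack{a\bmod m/k\\ (a_1,a_2,m/k)=1}}G_{m/k}(a,u/k)\\
&\ll m^{n/2+\ve}(m,u)^{n/2-2}.
\end{split}
\end{equation}
This contains the bound for $\rho(m)$.

Let $p\nmid b$ and $p\nmid u$, and let $V_u$ be the section of $V$ by $u\cdot x=0$. Summing along lines through the origin, we find
\[
\cS_p(u)=1+p\#V_u(\FF_p)-\#V(\FF_p).
\]
By Lemmas \ref{lem:geom}(d) and \ref{lem:quoted}(c), this is $O(p^{(n-1)/2})$, and it is $O(p^{n/2-1})$ if $p\nmid\Gamma(u)$.

In the latter case we also have $\cS_{p^j}(u)=0$ for $j\geq2$. Indeed, the solutions $x$ in a given class modulo $p$ are permuted by $x\mapsto x+p^{j-1}y$, for any $y$ orthogonal modulo $p$ to $\nabla Q_1(x)$ and $\nabla Q_2(x)$. So the class contributes zero unless $u$ lies in the span of these gradients modulo $p$. That would force $p\nmid x$ and make $x$ a singular point of $V_u$.

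If $\Gamma(u)\neq0$, let $m_1$ be the part of $m$ composed of primes dividing $b\Gamma(u)$. There are $O((R|u|)^\ve)$ choices of $m_1\leq R$. By \eqref{crude}, each contributes
\[
\ll R^\ve\gcd(u)^{n/2-2}m_1^{n/2}(R/m_1)^{n/2}.
\]
If $\Gamma(u)=0$, let $m_1$ be the square-full part of $m$. We use \eqref{crude} for $m_1$, and the bound $\cS_p(u)\ll p^{(n-1)/2}(p,u)^{(n-3)/2}$, valid for all $p$, for the other primes. The result follows because $\sum m_1^{-1/2}\ll R^\ve$ over square-full $m_1\leq R$.
\end{proof}

For $1\ll T'\ll X^2$ define
\begin{align*}
\Sigma(m,T')&=\sum_{\substack{x\in\ZZ^n\\ m\mid Q(x)}}w\Big(\frac{|x|}X\Big)g\Big(\frac{|Q(x)|}{mT'}\Big),\\
\Sigma_0(m,T')&=\rho(m)\int_{\RR^n}w\Big(\frac{|x|}X\Big)g\Big(\frac{|Q(x)|}{mT'}\Big)\dd x.
\end{align*}
Both vanish unless $m\ll D_0:=X^2/T'$. When $m$ is much smaller than $D_0$, the weight confines $x$ to a thin neighbourhood of the cone over $V(\RR)$. The next lemma includes this range.

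\begin{lem}\label{lem:level}
We have $\Sigma_0(m,T')\ll m^\ve X^{n-4}T'^2$ and
\[
\sum_{m=1}^\infty|\Sigma(m,T')-\Sigma_0(m,T')|\ll X^\ve\big(D_0^{n/2}+X^2D_0^{(n-3)/2}\big).
\]
\end{lem}

\begin{proof}
Put $\Lambda=D_0/m\gg1$, and let $\widehat g$ be the Fourier transform of the smooth function $g(|\cdot|)$ on $\RR^2$. By Poisson summation,
\begin{gather*}
\Sigma(m,T')=\Big(\frac Xm\Big)^n\sum_{u\in\ZZ^n}\cS_m(u)K_m(u),\\
K_m(u)=\Lambda^{-2}\int_{\RR^2}\widehat g(\beta/\Lambda)J(\beta,Xu/m)\dd\beta,
\end{gather*}
and the term $u=0$ is $\Sigma_0(m,T')$. The function $\kappa^{-1/2}$ is integrable on the unit circle, and $n/2>2$. So Lemma \ref{lem:J} gives $K_m(0)\ll\Lambda^{-2}$, which proves the first claim. For $u\neq0$, splitting the integral at $|\beta|=c_0X|u|/m$ gives
\[
K_m(u)\ll\Big(\frac m{D_0}\Big)^2\Big(\frac{X|u|}m\Big)^{2-n/2}\Big(1+\frac{|u|}{U_1}\Big)^{-A},\qquad U_1=\frac{D_0}X.
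\]
The sum to be estimated is therefore
\[
\ll\frac{X^{n/2+2}}{D_0^2}\sum_{u\neq0}|u|^{2-n/2}\Big(1+\frac{|u|}{U_1}\Big)^{-A}\sum_{m\ll D_0}\frac{|\cS_m(u)|}{m^{n/2}}.
\]
Apply Lemma \ref{lem:Sm} on dyadic ranges, and sort $u$ by $k=\gcd(u)$. Up to a factor $X^\ve$, the vectors with $\Gamma(u)\neq0$ contribute
\[
\ll\sum_kk^{1/2}(U_1/k)^{n/2+2}\ll U_1^{n/2+2}
\]
to the sum over $u$. By Lemmas \ref{lem:geom}(c) and \ref{lem:quoted}(a), $\Gamma$ has $O(R^{n-2+\ve})$ integer zeros of norm at most $R$. So its zeros contribute
\[
\ll D_0^{1/2}\sum_kk^{1/2}(U_1/k)^{n/2}\ll D_0^{1/2}U_1^{n/2}.
\]
These are the two terms in the lemma.
\end{proof}

\subsection{M\"obius Inversion}

We first note that for all $T\geq1$,
\begin{equation}\label{upper}
\#\{x\in\ZZ^n:|x|\asymp X,\ Q(x)\neq0,\ |t(x)|\leq T\}\ll X^{n-2+\ve}T.
\end{equation}
The singular fibres are covered by Lemma \ref{lem:quoted}(b). For the rest, take non-negative weights and a dyadic range $|t(x)|\asymp T'$. If $T'\leq X^\theta$, we use Proposition \ref{prop:main}(a) and \eqref{M1bound}. Otherwise the count is $\ll\sum_m\Sigma(m,T')$, which is $O(X^{n-2+\ve}T')$ by Lemma \ref{lem:level} since $\theta>4/7$.

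We can now prove Proposition \ref{prop:main}(b). We may assume that $T\ll X^2$, as both sides vanish otherwise. Since $T$ is large, the singular fibres do not meet the support of $f$. M\"obius inversion gives
\[
\cM(f)=\sum_{k,d}\mu(k)\Sigma(dk,T/k),\qquad \cM_2(f)=\sum_{k,d}\mu(k)\Sigma_0(dk,T/k),
\]
where only $d\ll X^2/T$ occur. (The definitions of $\Sigma$ and $\Sigma_0$, and the bound for $\Sigma_0$, are valid for any $T'>0$.)

Let $K=X^{1/200}$. A vector $x$ counted by a term with $k>K$ has $|t(x)|\ll T/K$, and it occurs for $O(X^\ve)$ pairs $(k,d)$. So by \eqref{upper} these terms contribute $O(X^{n-2+\ve}T/K)$ to $\cM(f)$. By the first bound of Lemma \ref{lem:level}, the same is true for $\cM_2(f)$. Applying the second bound for each $k\leq K$, we obtain
\[
\frac{\cM(f)-\cM_2(f)}{X^{n-2+\ve}T}\ll\frac1K+X^2\Big(\frac KT\Big)^{n/2+1}+X\Big(\frac KT\Big)^{(n-1)/2}.
\]
As $T/K\gg X^{23/40}$ and $n\geq5$, the last two terms are $O(X^{-1/80})$. This completes the proof of Proposition \ref{prop:main}.

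\subsection{Summing the Constants of the Fibres}

Put
\[
\Psi_1(s)=2\zeta(n-2)\Phi_1(s),\qquad\Psi_2(s)=2\zeta(n-2s)\Phi_2(s),\qquad C=2\zeta(n-2)\tau.
\]
Since $\int_{\ZZ_p^n}|Q(x)|_p^{-s}\dd x=(1-p^{2s-n})^{-1}I_p(s)$, for $\re(s)<1$ we have
\[
\Psi_2(s)=\frac1n\int_{S^{n-1}}|Q(x)|^{-s}\dd x\,\sum_d\sigma(d)d^s.
\]
Polar coordinates therefore give
\begin{equation}\label{polar}
\cM_2(f)=\iint f(y,y^2/D)\dd(y^n)\dd\nu(D),
\end{equation}
where $\nu$ is a measure supported on $D\gg1$ with $\int D^s\dd\nu=\Psi_2(s)$. By Lemma \ref{lem:Phi2}, the only pole of $\Psi_2$ in $\re(s)\leq3/2$ is at $s=1$, with residue $-C/n$.

\begin{lem}\label{lem:Phi1}
The function $\Phi_1(s)-\frac{\tau}{(n-2)(s-1)}$ continues holomorphically, with polynomial growth, to $\re(s)>1-1/700$.
\end{lem}

\begin{proof}
Let $f(y,z)=w(y/X)g(z/T)$, with $w\geq0$ fixed and non-zero, and let $\widetilde g(s)=\int g(z)z^{s-1}\dd z$. Moving the line of integration to $\re(s)=3/2$, we find
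\begin{align*}
\int g\Big(\frac{y^2}{DT}\Big)\dd\nu(D)&=\frac1{2\pi i}\int_{(1/2)}\widetilde g(s)\Big(\frac T{y^2}\Big)^s\Psi_2(s)\dd s\\
&=\frac{C\widetilde g(1)T}{ny^2}+O\Big(\frac{T^{3/2}}{y^3}\Big).
\end{align*}
Hence
\[
\cM_2(f)=C\widetilde g(1)T\int w(y/X)y^{n-3}\dd y+O(X^{n-3}T^{3/2}).
\]
Now take $X=T^{1/\theta}$, so that both parts of Proposition \ref{prop:main} apply. Comparing $\cM_1(f)$ with $\cM_2(f)$ gives
\[
\sum_tc(t)g(|t|/T)=\frac\tau{n-2}\int_0^\infty g(z/T)\dd z+O(T^{1-1/700}),
\]
with an implied constant controlled by finitely many derivatives of $g$. Apply this with $g(z)=g_0(z)z^{-s}$, where $g_0$ generates a smooth dyadic partition of unity, and sum over $T=1,2,4,\ldots$.
\end{proof}

\subsection{The Height Zeta Function}

We now prove Theorem \ref{thm:HZF}. The claims about $\Phi_1$ and $\Phi_2$ are Lemmas \ref{lem:Phi1} and \ref{lem:Phi2}.

Let $\chi$ be a smooth function with $\chi(y)=0$ for $y\leq1$ and $\chi(y)=1$ for $y\geq2$. Put $\varphi(y,z)=\chi(yz^{-1/\theta})$, and define $G_0$ for $\re(s)>1$ by
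\begin{equation}\label{split}
\cM(f_s)=\cM_1(\varphi f_s)+\cM_2((1-\varphi)f_s)+G_0(s).
\end{equation}
Decompose $\varphi f_s$ and $(1-\varphi)f_s$ by smooth dyadic partitions in both variables. Each piece is $(X^{n-2}T)^{-s}$ times a function of scale $(X,T)$ with $\|W\|_{C^k}\ll(1+|s|)^k$. Only pieces with $X\gg1$ and $1\ll T\ll X^2$ contribute. Proposition \ref{prop:main}(a) applies to the pieces of $\varphi f_s$, and (b) applies to the others. Since $X^{n-2}T\ll X^n$, it follows that $G_0$ is holomorphic, with polynomial growth, for $\re(s)>1-1/(700n)$.

The two main terms in \eqref{split} can be evaluated exactly. Let
\[
\varpi(v)=\int_0^\infty\chi'(y)y^{-v}\dd y,\qquad a_1=\frac{n-2+\theta}\theta,\qquad a_2=\frac{n-2+\theta}{2-\theta}.
\]
The function $\varpi$ is entire and bounded in vertical strips, and $\varpi(0)=1$. Write $s=1+v$. Integrating by parts in $y$, in the definition of $\cM_1$ and in \eqref{polar}, we obtain
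\begin{align*}
\cM_1(\varphi f_s)&=\frac{\Psi_1(1+a_1v)}v\,\varpi((n-2)v),\\
\cM_2((1-\varphi)f_s)&=\frac{\Psi_2(1-a_2v)}v\,\varpi\Big(-\frac{n\theta v}{2-\theta}\Big).
\end{align*}
So $\cM(f_s)$ continues with polynomial growth to some half-plane $\re(s)>1-\delta$, and its only pole there is at $s=1$. By \eqref{zeta}, the same holds for $Z_{U,H}(s)$.

It remains to identify the polar part. Let $\psi_i$ be the constant term of $\Psi_i$ at $s=1$. The coefficient of $v^{-2}$ in $\cM(f_s)$ is
\[
\frac C{(n-2)a_1}+\frac C{na_2}=\frac{2C}{n(n-2)}=\frac C{n-2}-\frac Cn,
\]
and the coefficient of $v^{-1}$ is
\[
\psi_1+\psi_2+C\varpi'(0)\Big(\frac1{a_1}-\frac\theta{(2-\theta)a_2}\Big)=\psi_1+\psi_2.
\]
Thus $\cM(f_s)-(\Psi_1(s)+\Psi_2(s))/(s-1)$ is regular at $s=1$. Finally, with $\varrho=\zeta'(n-2)/\zeta(n-2)$ we have
\[
\frac{\Psi_1(s)}{2\zeta((n-2)s)}=\Phi_1(s)-\varrho\tau+O(|v|),\qquad
\frac{\Psi_2(s)}{2\zeta((n-2)s)}=\Phi_2(s)+\varrho\tau+O(|v|).
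\]
The terms $\varrho\tau$ cancel. Hence $Z_{U,H}(s)-(\Phi_1(s)+\Phi_2(s))/(s-1)$ is regular at $s=1$, which proves the formula in Theorem \ref{thm:HZF}.

\subsection{The Asymptotic Formula}

Let $\gamma$ be the sum of the constant terms of $\Phi_1$ and $\Phi_2$ at $s=1$. Their residues add up to $c_{Y,H}$, so we have shown that
\[
Z_{U,H}(s)-\frac{c_{Y,H}}{(s-1)^2}-\frac\gamma{s-1}
\]
is holomorphic, with polynomial growth, on a half-plane $\re(s)>1-\delta$. For a Dirichlet series with non-negative coefficients and these properties, the Tauberian theorem \cite[Thm. A.1]{CT01} states that the counting function equals the residue of $Z_{U,H}(s)B^s/s$ at $s=1$, up to $O(B^{1-\delta'})$ for some $\delta'>0$. This residue is
\[
c_{Y,H}B\log B+(\gamma-c_{Y,H})B.
\]
This proves Theorem \ref{thm:asym} and the last assertion of Theorem \ref{thm:HZF}.

\end{document}
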